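\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Free}{\mathcal F}
\newcommand{\Lip}{\mathrm{Lip}_0}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Free spaces that embed into $L_1$]{A characterisation of the Lipschitz-free spaces over doubling metric spaces that embed into $L_1$}
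\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz-free space $\Free(M)$ over a doubling metric space $M$ is isomorphic to a subspace of $L_1$ if and only if $M$ embeds stochastically into trees. For infinite $M$ the space $\Free(M)$ is then isomorphic to $\ell_1$ or to $L_1$. The same condition decides whether $\Lip(M)$ is isomorphic to $\ell_\infty$, and whether the $1$-Wasserstein space over $M$ admits a bi-Lipschitz embedding into $L_1$. The result is quantitative: an embedding of $\Free(M)$ into $L_1$ with distortion $D$ yields random trees with distortion $O(D^2\log 2D)$.
\end{abstract}

\maketitle

\section{Introduction}

A metric space $M$ \emph{embeds stochastically into trees} if there is a constant $s$ such that every finite subset of $M$ carries a random spanning tree $T$ whose path metric satisfies $\E\,d_T(x,y)\leq s\,d(x,y)$ for all $x,y$. The notion originates in the design of algorithms \cite{akpw,bar,frt}. The Lipschitz-free space of a tree is an $L_1$-space, so averaging over $T$ embeds the free space $\Free(M)$ into an $L_1$-space. This observation goes back to Charikar \cite{cha} and to Indyk and Thaper \cite{it} (see also \cite{mv}). Gartland \cite{gar} developed it for infinite spaces and obtained many examples where $\Free(M)$ is even isomorphic to an $L_1$-space.

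Several properties of $\Free(M)$ are known to be equivalent to a geometric property of the complete metric space $M$. The Daugavet property corresponds to length spaces \cite{gpr}, and the Radon--Nikod\'ym property to purely $1$-unrectifiable spaces \cite{agpp}. By a theorem of Godard \cite{god}, $\Free(M)$ is \emph{isometric} to a subspace of an $L_1$-space exactly when $M$ is a subset of an $\R$-tree. To the best of our knowledge no isomorphic counterpart of Godard's theorem has been found, even for subsets of the plane. What is available is a list of obstructions. Naor and Schechtman \cite{ns}, building on Kislyakov \cite{kis}, showed that $\Free(\R^2)$ does not embed into $L_1$. Estimates for recursively defined graphs, and sharp estimates for grids, appear in \cite{bgs,go}. Kania and K\k{a}kol \cite{kk} treated products of a set of positive length with a Cantor set. These arguments rely on the product or recursive structure of the space.

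We prove that for doubling metric spaces the observation above has a converse (Theorem~\ref{th:main}): \emph{$\Free(M)$ embeds into $L_1$ only if $M$ embeds stochastically into trees}. This covers all subsets of finite-dimensional normed spaces. If $c(M)$ and $s(M)$ denote the optimal distortions in the two problems, then
\[
c(M)\leq s(M)\leq C\,c(M)^2\log\bigl(2c(M)\bigr),
\]
where $C$ depends only on the doubling constant. It follows that a free space over an infinite doubling space cannot sit inside $L_1$ without being isomorphic to $\ell_1$ or to $L_1$ (Theorem~\ref{th:structure}). We do not know whether the doubling hypothesis can be removed.

By duality, the task is to find one tree that is good for a given weighting of the pairs of points. The usual method \cite{bar,frt} cuts the space at every scale, and it loses a logarithm already on the real line. We cut only at some places and scales, and elsewhere we let the tree run along subsets of $M$ that resemble a line. This division is modelled on Jones' travelling salesman theorem \cite{jon} and on corona decompositions \cite{ds}. The embedding into $L_1$ serves to bound the total price of the cuts. To use it we pass to level sets and test against sums with random signs, as is done for particular spaces in \cite{ns,bgs,go}. The test functions are inspired by the moats of \cite{akr}.

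The plan is the following. Section~\ref{sec:metric} is purely metric and contains the construction of the trees. Section~\ref{sec:main} proves the characterisation. Section~\ref{sec:structure} identifies the free spaces that embed into $L_1$, together with their duals. Section~\ref{sec:remarks} collects some comments and two problems.

\textbf{Notation:} Scalars are real, $L_1$ means $L_1[0,1]$, and $B(x,r)$ is a closed ball. For a metric space $M$ with a base point $0$, we write $\Lip(M)$ for the space of Lipschitz functions vanishing at $0$. Its predual $\Free(M)$ is the closed span of the evaluations $\delta_x$ (see \cite{wea}). If $M$ is finite we identify $\Free(M)$ with the signed measures on $M$ of total mass zero. If $N\subset M$ then $\Free(N)$ is isometric to a subspace of $\Free(M)$. We let $c(M)$ be the infimum of those $D$ for which there is a linear map $\Phi$ from $\Free(M)$ into some $L_1$-space with $\norm{\mu}\leq\norm{\Phi\mu}\leq D\norm{\mu}$.

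A set is \emph{$r$-separated} if its points are at mutual distance at least $r$. We call $M$ \emph{$(C_0,n)$-doubling} if, whenever $0<r\leq R$, every $r$-separated subset of a ball of radius $R$ has at most $C_0(R/r)^n$ points. A space is doubling exactly when this holds for some $C_0$ and $n$, and the condition passes to subsets. We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ that depends only on $C_0$ and $n$. A set $S$ \emph{separates} $x$ and $y$ if it contains exactly one of them.

Two results on graphs will be needed. The first is due to Gottlieb \cite{got} (see also \cite{blw}) and the second to Gupta \cite{gup}. An edge $uv$ of a graph on a metric space is given the length $d(u,v)$, and $d_H$ is the path metric of the graph $H$.

\begin{theorem}\label{th:spanner}
Let $N$ be a finite $(C_0,n)$-doubling metric space whose minimal spanning tree has length $\ell$. Then there is a graph $H$ with vertex set $N$ such that $d_H\leq 2d$ and the total length of $H$ is $\lesssim\ell$.
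\end{theorem}

\begin{theorem}\label{th:gupta}
Let $T$ be a finite tree with arbitrary positive edge lengths and let $N$ be a set of vertices of $T$. Then there is a tree $T'$ with vertex set $N$ and positive edge lengths such that $d_T\leq d_{T'}\leq 8d_T$ on $N\times N$.
\end{theorem}

\section{Random trees and straight sets}\label{sec:metric}

\begin{definition}
A \emph{spanning tree} of a finite metric space $M$ is a tree $T$ with vertex set $M$. We denote by $s(M)$ the least $s$ for which there is a random spanning tree with $\E\,d_T(x,y)\leq s\,d(x,y)$ for all $x,y\in M$. For infinite $M$, $s(M)$ is the supremum of $s(N)$ over the finite sets $N\subset M$.
\end{definition}

Every spanning tree satisfies $d_T\geq d$. By Theorem~\ref{th:gupta}, admitting all tree metrics that dominate $d$ would change $s(M)$ by a factor of at most $8$.

For the rest of this section $M$ is a finite $(C_0,n)$-doubling space with at least two points. A \emph{weight} is a non-negative function $w$ on the two-point subsets of $M$, and we put $\langle w,\rho\rangle=\sum_{\{x,y\}}w(x,y)\rho(x,y)$. The minimax theorem, applied to the payoff $d_T(x,y)/d(x,y)$, gives the following standard fact.

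\begin{lemma}\label{lem:minimax}
If for every weight $w$ there is a spanning tree $T$ with $\langle w,d_T\rangle\leq s\langle w,d\rangle$, then $s(M)\leq s$.
\end{lemma}

Fix integers $k_0<k_1$ such that $2^{-k_0}\geq\diam M$ and all non-zero distances in $M$ exceed $2\cdot2^{-k_1}$. For $k_0\leq k\leq k_1$ fix a maximal $2^{-k}$-separated set $N_k\subset M$.

\begin{definition}
A \emph{site} of \emph{level} $k$ is a pair $a=(z,k)$ with $z\in N_k$. We write $z_a=z$ and $r_a=2^{-k}$. A non-empty set $V\subset M$ is \emph{straight} if there is $t\colon V\to\R$ such that
\[
d(u,v)\leq|t(u)-t(v)|\leq 2d(u,v)\qquad(u,v\in V).
\]
\end{definition}

Bump functions attached to nested sites cannot in general be added without increasing the Lipschitz constant. The next proposition says that straight sets are the only obstacle. We set $L=1+2^{n+1}C_0$.

\begin{proposition}\label{prop:select}
Let $\B$ be a set of sites. There are a subset $\K\subset\B$, functions $\varphi_a\colon M\to\R$ for $a\in\K$, and straight sets $V_a\subset B(z_a,9r_a)$ for $a\in\B$, with the following properties:
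\begin{enumerate}[(a)]
\item $\varphi_a=r_a/2$ on $B(z_a,r_a)$ and $\varphi_a=0$ outside $B(z_a,2r_a)$.
\item $\sum_{a\in\K}|\varphi_a(u)-\varphi_a(v)|\leq L\,d(u,v)$ for all $u,v\in M$.
\item If $\B'\subset\B$ and the sets $V_a$, $a\in\B'$, are pairwise disjoint, then $\sum_{a\in\B'}r_a\lesssim\sum_{a\in\K}r_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
We examine the sites of $\B$ one by one, in order of non-decreasing radius, and decide whether to keep them. The \emph{zone} of a kept site $a$ is $Z_a=B(z_a,3r_a)$. Suppose that it is the turn of $a$. A step $uv$ has \emph{cost} $0$ if $u$ and $v$ lie in a common zone of a site kept earlier, and cost $d(u,v)$ otherwise. Let $\rho_a(u)$ be the least total cost of a finite chain of steps from $B(z_a,r_a)$ to $u$. We keep $a$ if $\rho_a\geq r_a/2$ outside $B(z_a,2r_a)$, and in that case we put
\[
\varphi_a=\max\{r_a/2-\rho_a,0\}.
\]
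Let $\K$ be the set of kept sites and let $R=\sum_{a\in\K}r_a$. Then (a) holds. Moreover $\varphi_a$ is $1$-Lipschitz and is constant on each earlier zone.

To check (b), fix $u\neq v$. If $r_a\geq d(u,v)$ and $\varphi_a(u)\neq\varphi_a(v)$, then $u,v\in Z_a$, so all later functions agree at $u$ and $v$. Hence the sites with $r_a\geq d(u,v)$ contribute at most $d(u,v)$ to the sum. At each level at most $2^nC_0$ of the functions are non-zero at a given point, and $0\leq\varphi_a\leq r_a/2$. Hence the sites with $r_a<d(u,v)$ contribute at most $2^{n+1}C_0\,d(u,v)$.

Now let $a\in\B\setminus\K$. Among the chains from $B(z_a,r_a)$ to $M\setminus B(z_a,2r_a)$ of cost less than $r_a/2$, choose one with the fewest steps and call it $\Gamma_a$. To each of its steps of cost $0$ assign an earlier zone containing both ends. By minimality, no zone is assigned twice and all the points of $\Gamma_a$ except the last lie in $B(z_a,2r_a)$. The assigned zones have diameter at most $6r_a$, so they are contained in $B(z_a,8r_a)$. The ends of $\Gamma_a$ are more than $r_a$ apart, so the steps of cost $0$ account for at least half of its length. Therefore
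\begin{equation}\label{eq:chain}
\operatorname{length}(\Gamma_a)\leq 12\sum\{r_{a'}: Z_{a'}\text{ is assigned to a step of }\Gamma_a\}.
\end{equation}

Go through $\B\setminus\K$ in order of non-increasing radius, and retain $\Gamma_a$ if $B(z_a,8r_a)$ contains no point of a chain retained before. Every assigned zone contains a point of its chain. Thus no zone is assigned to two retained chains, and by \eqref{eq:chain} these chains have total length at most $12R$. Apply Theorem~\ref{th:spanner} to the set of points of each retained chain $\Gamma$. We obtain graphs $H_\Gamma$ whose lengths add up to $\lesssim R$.

For $a\in\K$ put $V_a=\{z_a\}$. For $a\in\B\setminus\K$ there is a retained chain $\Gamma$ of diameter at least $r_a$ with a point $v_0\in B(z_a,8r_a)$. Take a shortest path $v_0,v_1,\dots$ in $H_\Gamma$ from $v_0$ to a point at distance at least $r_a/2$ from $v_0$. Let $i$ be the least index with $d_{H_\Gamma}(v_0,v_i)\geq r_a/2$, and put
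\[
V_a=\{v_0,\dots,v_{i-1}\}\subset B(z_a,9r_a).
\]
The function $t=d_{H_\Gamma}(v_0,\cdot)$ shows that $V_a$ is straight. The first $i$ edges of the path have total length at least $r_a/2$, and each has an end in $V_a$. If the sets $V_a$, $a\in\B'$, are disjoint, then an edge of one of the graphs $H_\Gamma$ is counted in this way for at most two sites of $\B'$. This gives (c).
\end{proof}

We turn to the construction of trees. Fix a weight $w$. For $S\subset M$ let $b(S)$ be the total weight of the pairs separated by $S$, and let $b_r(S)$ be the total weight of those among them that are at distance at most $r$. The \emph{capacity} of a site $a$ is
\[
\capa(a)=\min\{b_{r_a}(U): B(z_a,r_a)\subset U\subset B(z_a,2r_a)\},
\]
and we fix a set $U_a$ at which the minimum is attained. Sites of level $k_0$ or $k_1$ have capacity $0$. In what follows $\lambda$ ranges over the integer powers of $2$, and
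\[
\B_\lambda=\{a:\lambda/2<\capa(a)\leq\lambda\}.
\]

\begin{proposition}\label{prop:tree}
Suppose that a straight set $V_a\subset B(z_a,9r_a)$ is given for every site of positive capacity. Let $R_\lambda\geq0$ be numbers such that $\sum_{a\in\B'}r_a\leq R_\lambda$ whenever $\B'\subset\B_\lambda$ and the sets $V_a$, $a\in\B'$, are pairwise disjoint. Then $M$ has a spanning tree $T$ with
\[
\langle w,d_T\rangle\lesssim\langle w,d\rangle+\sum_\lambda\lambda R_\lambda.
\]
\end{proposition}

The proof rests on the following lemma, which decides where to cut.

\begin{lemma}\label{lem:cutting}
Under the hypotheses of Proposition~\ref{prop:tree}, one can attach a straight set $W(a)$ to some of the sites, and divide all sites into \emph{free} and \emph{cutting} ones, in such a way that:
\begin{enumerate}[(a)]
\item The sites of levels $k_0$ and $k_1$ are cutting.
\item If $a$ is free, then $W(a)$ is defined and $\dist(z_a,W(a))\leq12r_a$. Moreover $W(a')$ is defined and equals $W(a)$ for every site $a'$ with $r_{a'}=2r_a$ and $d(z_a,z_{a'})\leq5r_a$.
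\item $\sum_{a\text{ cutting}}r_a\capa(a)\lesssim\sum_\lambda\lambda R_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda_a=\lambda$ if $a\in\B_\lambda$. Order the sites of positive capacity by non-increasing $\lambda_a$ and, for equal $\lambda_a$, by non-increasing radius. Going through them in this order, declare $a$ a \emph{spine} unless there is an earlier spine $I$ with $r_I\geq r_a$ and $\dist(z_a,V_I)\leq10r_a$. Then:
\begin{enumerate}[(S1)]
\item For every $a$ of positive capacity there is a spine $J$ with $\lambda_J\geq\capa(a)$, $r_J\geq r_a$ and $\dist(z_a,V_J)\leq10r_a$.
\item If the spine $I$ precedes the spine $J$ and $r_I\geq r_J$, then $\dist(V_I,V_J)>r_J$.
\end{enumerate}
By (S2), the spines in one $\B_\lambda$ have disjoint sets $V_J$. Hence
\begin{equation}\label{eq:spines}
\sum_{J\text{ spine}}\lambda_Jr_J\leq\sum_\lambda\lambda R_\lambda.
\end{equation}

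A spine $I$ is \emph{eligible} for an arbitrary site $a$ if $r_I\geq r_a$ and $\dist(z_a,V_I)\leq12r_a$. The first eligible spine $I$, if there is one, is the \emph{owner} of $a$, and we then put $W(a)=V_I$. We call $a$ free if its level is neither $k_0$ nor $k_1$, it has an owner, and every site $a'$ with $r_{a'}=2r_a$ and $d(z_a,z_{a'})\leq5r_a$ has the same owner. All other sites are cutting. Clearly (a) and (b) hold.

To prove (c), let $a$ be a cutting site of positive capacity. Say that $a$ is of the \emph{first kind} if some spine $I$ eligible for $a$ satisfies $\lambda_I\geq\capa(a)$ and $r_I\leq40r_a$. By the doubling property, a given spine plays this role for $\lesssim1$ sites. So the sites of the first kind contribute $\lesssim\sum_I\lambda_Ir_I$.

Suppose that $a$ is not of the first kind. Take $J$ as in (S1) and $v_a\in V_J$ with $d(z_a,v_a)\leq10r_a$. Since $J$ is eligible for $a$, the site $a$ has an owner $O$, which precedes or equals $J$. Hence $\lambda_O\geq\lambda_J\geq\capa(a)$, and so both $r_O$ and $r_J$ exceed $40r_a$. As $a$ is cutting, some site $a'$ with $r_{a'}=2r_a$ and $d(z_a,z_{a'})\leq5r_a$ is not owned by $O$. But $O$ is eligible for $a'$. Therefore $a'$ has an owner $I$, which strictly precedes $O$.

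We have $r_I\geq2r_a$ and $\dist(z_a,V_I)\leq29r_a$. Also $\dist(z_a,V_I)>12r_a$, because $I$ cannot be eligible for $a$. Consequently
\begin{equation}\label{eq:whitney}
2r_a<\dist(v_a,V_I)\leq40r_a,\qquad v_a\in B(z_I,30r_I).
\end{equation}
The spine $I$ precedes $J$. If we had $r_I\geq r_J$, then (S2) would give $r_J<40r_a$, which is false. Thus $r_I<r_J$, and the choice of the order forces $\lambda_J<\lambda_I$. We charge $a$ to the pair $(I,J)$.

Fix $I$ and $\lambda<\lambda_I$. The spines $J\in\B_\lambda$ that occur together with $I$ have $r_J>r_I$, and their sets $V_J$ meet $B(z_I,30r_I)$. By (S2) and the doubling property there are $\lesssim1$ of them. Fix one, and let $t$ witness that $V_J$ is straight. For each $a$ charged to $(I,J)$ consider the interval
\[
\Delta_a=[\,t(v_a)-r_a/2,\ t(v_a)+r_a/2\,].
\]
By \eqref{eq:whitney} these intervals lie in one interval of length $\lesssim r_I$. If $\Delta_a$ meets $\Delta_{\tilde a}$ and $r_{\tilde a}\leq r_a$, then $d(v_a,v_{\tilde a})\leq r_a$. So \eqref{eq:whitney} gives $r_{\tilde a}>r_a/40$, and moreover $d(z_a,z_{\tilde a})\leq21r_a$. It follows that each real number lies in $\lesssim1$ of the intervals. Hence the radii of the sites charged to $(I,J)$ add up to $\lesssim r_I$.

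Each of these sites has capacity at most $\lambda$. Summing over $J$ and over $\lambda<\lambda_I$, we see that the sites charged to pairs $(I,\cdot)$ contribute $\lesssim\lambda_Ir_I$. Now (c) follows from \eqref{eq:spines}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Order the cutting sites of each level arbitrarily. The \emph{label} $\ell_k(x)$ of a point $x$ is the first cutting site $a$ of level $k$ with $x\in U_a$. If there is none, we put $\ell_k(x)=*$. For $\ell_k(x)\neq*$, the set of points whose labels agree with those of $x$ at all levels up to $k$ is a \emph{cell} of level $k$. Cells of different levels are regarded as different.

There is one cell of level $k_0$, namely $M$, and the cells of level $k_1$ are the singletons. A cell of level $k$ has diameter at most $4\cdot2^{-k}$. The \emph{parent} of a cell of level $m>k_0$ is the cell of largest level $k<m$ that contains it. Choose a point $p_Q$ in each cell $Q$.

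Let $Q$ be a cell of level $k$, let $a$ be its label at that level, and let $Q'$ be a child of $Q$ of level $m\geq k+2$. For $k<l<m$ take a site $a_l$ of level $l$ with $d(p_{Q'},z_{a_l})\leq2^{-l}$. Then $p_{Q'}\in U_{a_l}$ while $\ell_l(p_{Q'})=*$, so $a_l$ is free. Since $p_{Q'}\in B(z_a,2r_a)$, Lemma~\ref{lem:cutting}(b) gives
\[
W(a)=W(a_{k+1})=\dots=W(a_{m-1}).
\]
We may therefore choose $v_{Q'}\in W(a)$ with
\begin{equation}\label{eq:attach}
d(p_{Q'},v_{Q'})\leq26\cdot2^{-m}.
\end{equation}

We build a tree $T_0$. Its vertices are the cells and, for each cell $Q$, a separate copy of the set of points $v_{Q'}$ chosen for the children of $Q$. Join the points of this copy by a path, in the order given by a function $t$ witnessing that $W(a)$ is straight, and join one of them to $Q$. Join a child $Q'$ directly to $Q$ if its level is $k+1$, and to the copy of $v_{Q'}$ otherwise. Every vertex represents a point of $M$, the cell $Q$ representing $p_Q$. We give each edge the distance between the points represented by its ends.

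Identify $M$ with the cells of level $k_1$. The triangle inequality gives $d_{T_0}\geq d$ on $M$. Along each of the paths just introduced we have $d_{T_0}\leq2d$. Together with \eqref{eq:attach}, this shows that a cell of level $k$ is at $d_{T_0}$-distance $\lesssim2^{-k}$ from each of its children. Summing a geometric series, we get
\begin{equation}\label{eq:depth}
d_{T_0}(x,Q)\lesssim2^{-k}\qquad\text{whenever $Q$ has level $k$ and $x\in Q$.}
\end{equation}

Let $x\neq y$ and let $m$ be the first level at which their labels differ. We claim that
\begin{equation}\label{eq:pair}
d_{T_0}(x,y)\lesssim d(x,y)+2^{-m}.
\end{equation}
Let $Q$ be the cell of largest level $k<m$ containing $x$; it also contains $y$. If $k=m-1$, the claim follows from \eqref{eq:depth}. Otherwise the children $Q'\ni x$ and $Q''\ni y$ of $Q$ have levels at least $m\geq k+2$. By \eqref{eq:attach} and \eqref{eq:depth}, the points $x$ and $y$ are at $d_{T_0}$-distance $\lesssim2^{-m}$ from $v_{Q'}$ and $v_{Q''}$ respectively. The path between these two vertices has length at most $2d(v_{Q'},v_{Q''})\lesssim d(x,y)+2^{-m}$. This proves \eqref{eq:pair}.

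Since $\ell_m(x)\neq\ell_m(y)$, there is a cutting site $a$ of level $m$ such that $U_a$ separates $x$ and $y$. Either $2^{-m}<d(x,y)$, or the pair is counted in $b_{r_a}(U_a)=\capa(a)$. Hence \eqref{eq:pair} and Lemma~\ref{lem:cutting}(c) give
\[
\langle w,d_{T_0}\rangle\lesssim\langle w,d\rangle+\sum_{a\text{ cutting}}r_a\capa(a)\lesssim\langle w,d\rangle+\sum_\lambda\lambda R_\lambda.
\]
Finally, contract the edges of length $0$ and apply Theorem~\ref{th:gupta} with $N=M$. Each edge $uv$ of the resulting tree has length at least $d(u,v)$. Lowering it to $d(u,v)$ produces a spanning tree $T$ with $d_T\leq8d_{T_0}$.
\end{proof}

\section{Metric characterisation of the free spaces that embed into $L_1$}\label{sec:main}

We begin by replacing an embedding into $L_1$ with a measure on subsets. This is the familiar coarea argument.

\begin{lemma}\label{lem:cuts}
Let $M$ be a finite metric space and let $D>c(M)$. There is a finite measure $\sigma$ on the non-empty proper subsets of $M$ such that
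\begin{align}
\sigma\{S:S\text{ separates $x$ and $y$}\}&\leq D\,d(x,y)&&(x,y\in M),\label{eq:upper}\\
\int|\mu(S)|\,d\sigma(S)&\geq\norm{\mu}&&(\mu\in\Free(M)).\label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
Let $\Phi\colon\Free(M)\to L_1(\nu)$ satisfy $\norm{\mu}\leq\norm{\Phi\mu}\leq D\norm{\mu}$, and put $f_\omega(x)=(\Phi\delta_x)(\omega)$. Let $\sigma$ be the image of $d\nu\,dt$ under the map $(\omega,t)\mapsto\{f_\omega>t\}$, restricted to non-empty proper subsets. The left-hand side of \eqref{eq:upper} equals $\norm{\Phi\delta_x-\Phi\delta_y}$. Since $\mu(M)=0$, we have $(\Phi\mu)(\omega)=\int_\R\mu\{f_\omega>t\}\,dt$, which gives \eqref{eq:lower}.
\end{proof}

Our main result is the following.

\begin{theorem}\label{th:main}
Let $M$ be a $(C_0,n)$-doubling metric space with at least two points. Then
\[
c(M)\leq s(M)\lesssim c(M)^2\log\bigl(2c(M)\bigr).
\]
In particular, $\Free(M)$ is isomorphic to a subspace of $L_1$ if and only if $M$ embeds stochastically into trees.
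\end{theorem}

One more lemma is required. It provides, for a site of capacity about $\lambda$, a random pair of points that is seldom separated by sets $S$ with $b(S)$ much smaller than $\lambda$. Let $M$ be finite and $(C_0,n)$-doubling, let $w$ be a weight, and let $\sigma$ be as in Lemma~\ref{lem:cuts}. With the notation of Section~\ref{sec:metric}, put
\[
\eta=\frac1{4L},\qquad\varepsilon=\frac{\eta}{8D},\qquad K=8\cdot3^nC_0^2\,\varepsilon^{-2n}.
\]

\begin{lemma}\label{lem:flow}
Let $a\in\B_\lambda$. There is a random pair $(x_a,y_a)$ with $x_a\in B(z_a,r_a)$ and $y_a\in B(z_a,3r_a)\setminus B(z_a,2r_a)$ such that the probability $p_a(S)$ that $S$ separates $x_a$ and $y_a$ satisfies:
\begin{enumerate}[(a)]
\item $p_a(S)\leq4b(S)/\lambda$ for every $S\subset M$.
\item $\int p_a\,d\sigma\leq4Dr_a$.
\item $\int_{\{b\leq\lambda/K\}}p_a\,d\sigma\leq\eta r_a$.
\end{enumerate}
\end{lemma}

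\begin{proof}
Write $r=r_a$, $X=B(z_a,r)$ and $Y=B(z_a,3r)\setminus B(z_a,2r)$. Consider the graph on $B(z_a,3r)$ whose edges are the pairs at distance at most $r$, with capacities given by $w$. The minimal cut between $X$ and $Y$ has value $\capa(a)>\lambda/2$. By the max-flow min-cut theorem there are finitely many paths from $X$ to $Y$, with positive values adding up to $\capa(a)$, such that the paths through any edge $uv$ have total value at most $w(u,v)$. A set that separates the ends of a path also separates one of its edges. Hence, for every $S$,
\begin{equation}\label{eq:flow}
\text{the paths whose ends are separated by $S$ have total value at most $b(S)$.}
\end{equation}

Call $S$ \emph{light} if $b(S)\leq\lambda/K$. Call a path \emph{bad} if the light sets separating its ends have $\sigma$-measure greater than $\eta r$. Partition $X$ and $Y$ into sets $X_i$ and $Y_j$ of diameter at most $2\varepsilon r$. By the doubling property we can do so with at most $K/8$ pairs $(i,j)$.

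Suppose that some bad path has ends $x_0\in X_i$ and $y_0\in Y_j$. Restrict $\sigma$ to the light sets separating $x_0$ and $y_0$, and scale it down to a measure $\tau$ of total mass $\eta r$. By \eqref{eq:upper}, every pair in $X_i\times Y_j$ is separated by sets of $\tau$-measure at least $\eta r-4D\varepsilon r=\eta r/2$. If $F$ is the total value of the paths from $X_i$ to $Y_j$, then integrating \eqref{eq:flow} yields
\[
F\cdot\frac{\eta r}{2}\leq\int b\,d\tau\leq\frac{\lambda}{K}\,\eta r.
\]
So $F\leq2\lambda/K$, and the bad paths have total value at most $\lambda/4$.

The remaining paths have total value at least $\lambda/4$. Pick one of them with probability proportional to its value, and let $x_a,y_a$ be its ends. Then (a) follows from \eqref{eq:flow}, and (b) follows from \eqref{eq:upper} because $d(x_a,y_a)\leq4r$. Condition (c) holds because the path is never bad.
\end{proof}

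\begin{proof}[Proof of Theorem~\ref{th:main}]
The class of $L_1$-spaces is stable under ultraproducts, so $c(M)$ is the supremum of $c(N)$ over finite $N\subset M$. We may therefore assume that $M$ is finite. The last assertion will follow because $\Free(M)$ is separable, and separable subspaces of $L_1$-spaces embed into $L_1$.

The inequality $c(M)\leq s(M)$ is the known direction. For a spanning tree $T$ the space $\Free(M,d_T)$ is isometric to $\ell_1^{|M|-1}$. Hence $\mu\mapsto\E\norm{\mu}_{\Free(M,d_T)}$ is the norm of a subspace of an $L_1$-space. For an optimal random tree it lies between $\norm\mu$ and $s(M)\norm\mu$.

For the converse, let $D>c(M)$, take $\sigma$ from Lemma~\ref{lem:cuts}, and fix a weight $w$. For each $\lambda$ apply Proposition~\ref{prop:select} to $\B_\lambda$. This gives a subset $\K_\lambda$, functions $\varphi_a$ and straight sets $V_a$. We claim that $R=\sum_{a\in\K_\lambda}r_a$ satisfies
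\begin{equation}\label{eq:claim}
R\leq64L^2D\,G_\lambda,\qquad\text{where}\quad G_\lambda=\int_{\{b>\lambda/K\}}\min\{1,4b/\lambda\}\,d\sigma.
\end{equation}

For $a\in\K_\lambda$ put $\mu_a=\E(\delta_{x_a}-\delta_{y_a})$, with $(x_a,y_a)$ from Lemma~\ref{lem:flow}. Then $\langle\varphi_a,\mu_a\rangle=r_a/2$ and $|\mu_a(S)|\leq p_a(S)$. Let $(\theta_a)$ be independent uniform signs. By Proposition~\ref{prop:select}(b), the function $\sum_a\theta_a\varphi_a$ is $L$-Lipschitz. Therefore, by \eqref{eq:lower},
\[
\frac R2=\E\Bigl\langle\sum_a\theta_a\varphi_a,\sum_a\theta_a\mu_a\Bigr\rangle
\leq L\,\E\Bigl\Vert\sum_a\theta_a\mu_a\Bigr\Vert
\leq L\int\Bigl(\sum_ap_a^2\Bigr)^{1/2}d\sigma.
\]
On the set $\{b\leq\lambda/K\}$ we bound the integrand by $\sum_ap_a$. By Lemma~\ref{lem:flow}(c), this part of the integral is at most $\eta R=R/(4L)$. On the complement, Lemma~\ref{lem:flow}(a) gives
\[
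\sum_ap_a^2\leq\min\{1,4b/\lambda\}\sum_ap_a.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:flow}(b), the remaining part of the integral is at most $(4DR\,G_\lambda)^{1/2}$. Thus $R/(4L)\leq(4DR\,G_\lambda)^{1/2}$, which is \eqref{eq:claim}.

By Proposition~\ref{prop:select}(c), the hypotheses of Proposition~\ref{prop:tree} hold with $R_\lambda\lesssim D\,G_\lambda$. For every number $\beta>0$ we have
\[
\sum_{\lambda<K\beta}\min\{\lambda,4\beta\}\leq8\beta+4\beta\log_2K\lesssim\beta\log(2D).
\]
Moreover $\int b\,d\sigma\leq D\langle w,d\rangle$ by \eqref{eq:upper}. Hence
\[
\sum_\lambda\lambda R_\lambda\lesssim D\log(2D)\int b\,d\sigma\leq D^2\log(2D)\,\langle w,d\rangle.
\]
Proposition~\ref{prop:tree} now provides a spanning tree with $\langle w,d_T\rangle\lesssim D^2\log(2D)\langle w,d\rangle$. Since $w$ was arbitrary, Lemma~\ref{lem:minimax} completes the proof.
\end{proof}

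\section{Isomorphic structure of the free spaces that embed into $L_1$}\label{sec:structure}

The random trees obtained above give more than an embedding: they also give a projection. For stochastic embeddings of a whole proper space this is due to Gartland \cite{gar}. Since our definition involves only finite subsets, we include a proof.

\begin{proposition}\label{prop:compl}
Let $M$ be a complete doubling metric space with $s=s(M)<\infty$. Then $\Free(M)$ is isomorphic to a complemented subspace of $L_1$.
\end{proposition}

\begin{proof}
Choose finite sets $0\in F_1\subset F_2\subset\cdots$ with dense union $F$, and random spanning trees $T_j$ of $F_j$ with $\E\,d_{T_j}\leq s\,d$. For a triple $\tau\in F_j^3$ let $m_j(\tau)\in F_j$ be its median in $T_j$. For all other $\tau\in F^3$ let $m_j(\tau)=0$. Put $\rho_j(\tau,\tau')=d_{T_j}(m_j(\tau),m_j(\tau'))$, and identify $x\in F$ with $(x,x,x)$.

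Then $(m_j,\rho_j)$ is a random element of the Polish space $\Omega=M^{F^3}\times[0,\infty)^{F^3\times F^3}$. For $\tau=(x,y,z)\in F_j^3$ we have
\[
d(0,m_j(\tau))\leq\rho_j(0,\tau)\leq d_{T_j}(0,x)+d_{T_j}(0,y)+d_{T_j}(0,z).
\]
Closed balls of $M$ are compact, so the laws are tight. Let $P$ be the weak limit of a subsequence. Then $\int\rho(x,y)\,dP\leq s\,d(x,y)$ for $x,y\in F$, and $P$-almost every $(m,\rho)$ satisfies:
\begin{enumerate}[(1)]
\item $m(x)=x$ for $x\in F$, and $d(m(\tau),m(\tau'))\leq\rho(\tau,\tau')$.
\item For every $i$, the restriction of $\rho$ to $F_i^3$ is the pull-back of the path metric of a tree with non-negative edge lengths, under a map from $F_i^3$ onto its vertex set.
\end{enumerate}
Indeed, both conditions are closed; for a fixed $i$, the second describes a finite union of polyhedral cones. It holds for $\rho_j$ when $j\geq i$, because the medians of triples from $F_i$ are the points of $F_i$ and the branch points of the subtree that they span.

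Let $Z_i$ be the space of measurable functions $u$ on $\Omega$, with values in the signed measures on $F_i^3$ of total mass zero, for which
\[
\norm u=\int\norm{u(m,\rho)}_{\Free(F_i^3,\rho)}\,dP<\infty,
\]
modulo those of norm zero. Split $\Omega$ into finitely many Borel sets according to the tree and the map in (2). On each of them the integrand equals $\sum_el_e|u(S_e)|$. Here $e$ runs over the edges, $l_e$ is the length of $e$, and $S_e$ is the preimage of one side of $e$. The numbers $u(S_e)$ can be prescribed freely, so $Z_i$ is a separable $L_1$-space. The inclusions $Z_i\subset Z_{i+1}$ are isometric. Hence the completion $Z$ of their union is an $\mathcal L_{1,1+\varepsilon}$-space for every $\varepsilon>0$, and so it is a separable $L_1$-space \cite{lp}.

Sending $\delta_x-\delta_y$, for $x,y\in F$, to the corresponding constant function defines an operator $A\colon\Free(M)\to Z$ of norm at most $s$. By (1), the formula
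\[
Bu=\int\sum_\tau u(m,\rho)(\{\tau\})\,\delta_{m(\tau)}\,dP
\]
defines an operator $B\colon Z\to\Free(M)$ of norm at most $1$, and $BA$ is the identity. Since $Z$ is isometric to a complemented subspace of $L_1$, we are done.
\end{proof}

Recall that $M$ is \emph{purely $1$-unrectifiable} if it contains no bi-Lipschitz copy of a compact subset of $\R$ of positive measure. We denote by $\mathcal P(M)$ the set of finitely supported probability measures on $M$ with the $1$-Wasserstein distance $\norm{\mu-\nu}_{\Free(M)}$.

\begin{theorem}\label{th:structure}
For an infinite complete doubling metric space $M$, the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $M$ embeds stochastically into trees.
\item $\Free(M)$ is isomorphic to $\ell_1$ or to $L_1$.
\item $\Lip(M)$ is isomorphic to $\ell_\infty$.
\item $\Free(M)$ is isomorphic to a subspace of $L_1$.
\item $\mathcal P(M)$ admits a bi-Lipschitz embedding into $L_1$.
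\end{enumerate}
When they hold, $\Free(M)$ is isomorphic to $\ell_1$ if and only if $M$ is purely $1$-unrectifiable.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). By Proposition~\ref{prop:compl}, $\Free(M)$ is isomorphic to an infinite-dimensional complemented subspace of $L_1$. By \cite[Theorem C]{agpp}, $\Free(M)$ has the Radon--Nikod\'ym property if $M$ is purely $1$-unrectifiable, and contains a copy of $L_1$ otherwise. In the first case it is isomorphic to $\ell_1$, by the theorem of Lewis and Stegall \cite{ls}. In the second case it is isomorphic to $L_1$, by the theorem of Enflo and Starbird \cite{es}. This also proves the last assertion.

(ii)$\Rightarrow$(iii) holds because $L_\infty$ is isomorphic to $\ell_\infty$.

(iii)$\Rightarrow$(iv). The separable space $\Free(M)$ is contained in $\Lip(M)^*$, which is isomorphic to the $L_1$-space $\ell_\infty^*$.

(iv)$\Rightarrow$(v) is immediate.

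(v)$\Rightarrow$(i). We use the linearisation argument of \cite{ns}. Suppose that $\mathcal P(M)$ embeds with distortion $D$, and let $N\subset M$ be finite. The set $\mathcal P(N)$ contains a translate of a ball of $\Free(N)$. Dilating and passing to an ultrapower, we embed all of $\Free(N)$ into an $L_1$-space with bi-Lipschitz distortion at most $D$. By weak$^*$ differentiation \cite{hm}, there is a linear embedding of distortion at most $D$ into the bidual, which is again an $L_1$-space. So $c(N)\leq D$, and Theorem~\ref{th:main} bounds $s(N)$ independently of $N$.
\end{proof}

\begin{remark}
Let $M$ be a complete doubling space with at least two points such that $\Free(M)$ has the Daugavet property. By \cite{gpr}, $M$ is a length space, so it is not purely $1$-unrectifiable. Hence $\Free(M)$ is either isomorphic to $L_1$ or does not embed into it at all.
\end{remark}

\section{Remarks and open questions}\label{sec:remarks}

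Theorem~\ref{th:main} can be used in both directions. First, any lower bound for random trees becomes a lower bound for the Wasserstein distance. By the proof of (v)$\Rightarrow$(i) above, for every finite $(C_0,n)$-doubling space $M$ with at least two points, an embedding of $\mathcal P(M)$ into $L_1$ has distortion
\[
\gtrsim\Bigl(\frac{s(M)}{\log 2s(M)}\Bigr)^{1/2}.
\]
No Sobolev inequality and no symmetry of $M$ are required. Second, linear results now have metric consequences. For instance, Freeman and Gartland \cite{fg} showed that the free space of a finite union of quasiconformal trees is isomorphic to an $L_1$-space. Such unions are doubling, so they embed stochastically into trees.

The doubling property enters our proof through Theorem~\ref{th:spanner}, through the counting arguments of Section~\ref{sec:metric}, and through the partitions in Lemma~\ref{lem:flow}. It is not needed for the inequality $c(M)\leq s(M)$, which suggests the following problem.

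\begin{question}
Let $M$ be an arbitrary metric space such that $\Free(M)$ embeds into an $L_1$-space. Does $M$ embed stochastically into trees?
\end{question}

For the $m\times m$ planar grid, both $c(M)$ and $s(M)$ are of order $\log m$ \cite{frt,go}, so our estimate is not sharp in that case. We know of no example in which the two quantities have different orders.

\begin{question}
Is $s(M)\lesssim c(M)$ for every $(C_0,n)$-doubling metric space $M$?
\end{question}

\end{document}
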